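\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\G{\mathcal{G}}
\def\ep{\varepsilon}
\def\pr{\mathrm{pr}}
\def\PD{\mathrm{PD}(1)}

\begin{document}
\title{Poisson-Dirichlet limits for words in random permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We substitute independent uniform permutations of $n$ points into a fixed word of a free group, and we determine the limit law of the long cycles of the resulting permutation. For every word that is not a proper power, the normalized cycle lengths converge to the Poisson-Dirichlet distribution, and the number of cycles is asymptotically normal with mean and variance $\log n$. The long cycles of such words are asymptotically independent unless the words are conjugate up to inversion. Their lengths are equidistributed modulo every integer, which yields the limit for proper powers as well. When the generators evolve by random transpositions, the cycle lengths converge to a chain that is composed of split-merge steps.
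\end{abstract}
\keywords{Word measure, random permutation, Poisson-Dirichlet distribution, split-merge chain, entropy, stacking.}
\subjclass[2020]{Primary 60C05, Secondary 20E05, 20P05, 60F05, 60G09}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}
Word measures are basic models of random permutations. One fixes an element $w$ of a free group and replaces its letters by independent uniform permutations of $n$ points. A word of length one gives a uniform permutation, whose cycle structure is classical. The number of its cycles is asymptotically normal with mean and variance $\log n$ \cite{Gon}, and its ranked cycle lengths, divided by $n$, converge to the Poisson-Dirichlet distribution $\PD$ \cite{Kin,VS}. See \cite{ABT} for an account.

For a general word, the short cycles are well understood. Nica \cite{Nica} shows that the number of cycles of a fixed length has the same limit law as for a uniform permutation if $w$ is not a proper power. Refinements and extensions are given in \cite{LP,PP,HP,KM}, and words in random mappings are studied in \cite{CP}. Cycles of fixed length contain only a vanishing fraction of the points, and Linial and Puder \cite{LP} name the long cycles among their open problems. Character theory gives access to special cases, such as commutators \cite{GS}, products of two words in disjoint sets of letters \cite{LST}, and the products that describe random surfaces \cite{Gam}. For general words, we know of no earlier limit theorem for the long cycles or for the number of cycles. The difficulty is that following a long cycle exposes a positive fraction of the values of the generators, and these values are used repeatedly.

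In this article, we find the limit law of the long cycles for every word. First, we show that the limit is $\PD$ if the word is not a proper power. The convergence holds jointly for several words, and jointly with the residues of the cycle lengths modulo any integer. This also determines the limit for proper powers. Second, we let the generators evolve by random transpositions and obtain an invariance principle for the cycle lengths. Third, we extend the central limit theorem for the number of cycles to all words that are not proper powers.

Our second result is modeled on Gufler's invariance principles for Cannings chains \cite{Guf}, which build on \cite{GPW}, and the proof of the first resembles their scheme. In that scheme, a large state is described by the law of the pattern that a finite sample forms in it. One step of the dynamics acts on the pattern by a transformation from a finite list, and convergence is checked for the transition kernels on the associated polynomials. Working with the laws of samples is what allows \cite{Guf} to include dust. This feature matters here, as we do not know in advance that the long cycles carry any mass. Our pattern is the permutation induced on the sample, and our dynamics multiplies one generator by a random transposition. Stationarity of this dynamics will force the pattern to be uniform.

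One transposition in a generator changes the value of the word by several transpositions, one for each occurrence of the letter. Their locations are deterministic functions of each other. The main step is to show that they nevertheless look like independent samples from the cycles. We deduce this from a first moment bound for almost invariant colorings and from the case of equality in an entropy inequality.

Section~\ref{sec:prelim} introduces graphs of words and sampled permutations. The results are stated in Section~\ref{sec:results}, and the limit objects are described in Section~\ref{sec:limit}. Section~\ref{sec:ex} shows what fails for a proper power. The proofs occupy Sections~\ref{sec:conv} to~\ref{sec:number}.

Several ingredients come from earlier work. First moment bounds in terms of entropy underlie the $f$-invariant of Bowen \cite{Bow} and the inequalities of Backhausz and Szegedy \cite{BS}. Our entropy inequality rests on the stackings of Louder and Wilton \cite{LW}. Shomroni \cite{Sho} uses stackings to prove inequalities of this kind for submodular functions and to bound expected numbers of invariant objects. We therefore do not claim the inequality itself as new. What we need is its case of equality and the consequences for long cycles. Consistent families of sampled permutations are the virtual permutations of \cite{KOV}, and their invariance under multiplication is studied in \cite{Tsi}. For the relation between random transpositions, the split-merge chain and $\PD$, see \cite{DMZZ,Sch}.

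\section{Preliminaries}\label{sec:prelim}
We write $[n]=\{1,\ldots,n\}$ and $\Z_d=\Z/d\Z$. Permutations act from the right, so $gh$ means first $g$ and then $h$.

\subsection{Words and their graphs}\label{sec:words}
We fix an alphabet $\Sigma$ with $r$ letters. A word is an element of the free group on $\Sigma$. For $\sigma=(\sigma_a)_{a\in\Sigma}\in S_n^\Sigma$, let $w(\sigma)\in S_n$ be the value of the word $w$. We call $w$ a \emph{non-power} if $w\neq1$ and $w$ is not of the form $u^k$ with $k\geq2$. Every nontrivial word is a power of a non-power. We call a family $w_1,\ldots,w_s$ of non-powers \emph{admissible} if $w_i$ is conjugate neither to $w_j$ nor to $w_j^{-1}$ for $i\neq j$.

Conjugating or inverting a word does not change the cycle lengths of its value. We therefore always assume that each $w_j$ is cyclically reduced, of length $\ell_j$, and that its last letter has exponent $+1$.

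The graph of the family consists of $s$ disjoint circles. The $j$-th circle has the vertex set $V_j=\{(j,i):0\leq i<\ell_j\}$, and we set $V=\bigcup_jV_j$. For $v=(j,i)$, let $v^+=(j,i+1\bmod\ell_j)$. If the $(i+1)$-th letter of $w_j$ is $a\in\Sigma$, we draw a \emph{forward} edge with label $a$ from $v$ to $v^+$. If this letter is $a^{-1}$, we draw a \emph{backward} edge with label $a$ from $v^+$ to $v$. An edge $e$ has origin $o(e)$ and terminus $t(e)$. Let $E_a$ be the set of edges with label $a$, and let $E^j_a$ consist of those in the $j$-th circle. As the words are cyclically reduced, $o$ and $t$ are injective on $E_a$.

For $v=(j,i)$, let $p_v$ be the prefix of $w_j$ of length $i$. Given $\sigma$ and $x\in[n]$, we define
\[x_v=x\,p_v(\sigma)^{-1}.\]
This is the starting point from which one arrives at $x$ after reading $p_v$.

\begin{lem}[Louder and Wilton \cite{LW}]\label{lem:stack}
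If $w_j$ is a non-power, then there is a total order on $V_j$ such that, for all $a\in\Sigma$ and $e,e'\in E^j_a$, we have $o(e)<o(e')$ if and only if $t(e)<t(e')$.
\end{lem}
The statement in \cite{LW} is that an immersion of a circle into a graph $\Gamma$ which is not a proper power lifts to an embedding into $\Gamma\times\R$. We apply it to the bouquet of $r$ loops and order the vertices by their heights. Two edges with the same label do not cross, which gives the lemma. We call such an order a \emph{stacking}. It also orders each set $E^j_a$. The reverse of a stacking is a stacking.

\subsection{Sampled permutations}
Let $d\in\N$, $g\in S_n$, and let $z=(z_1,\ldots,z_m)$ be a list of distinct points of $[n]$. The \emph{return time} $T_i$ is the smallest $T\geq1$ for which $z_ig^T$ is an entry of $z$. We define $\rho\in S_m$ by $z_ig^{T_i}=z_{\rho(i)}$. The \emph{sampled permutation} $R_z(g)$ is the permutation
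\[(i,k)\mapsto(\rho(i),k+T_i)\]
of $[m]\times\Z_d$. It belongs to the wreath product $G_m=\Z_d\wr S_m$, which is generated by $S_m$ and by the shifts $(i,k)\mapsto(i,k+k_i)$. For $d=1$, it is just $\rho$. If $z$ has repeated entries, we let $R_z(g)$ be the identity. A transposition of two entries of $z$ fixes all other points, hence
\begin{equation}\label{eq:mult}
R_z\big((z_i\;z_{i'})\,g\big)=(i\;i')\,R_z(g).
\end{equation}

For $m\leq M$, the projection $\pr_m:G_M\to G_m$ deletes the indices above $m$ from the cycles and adds up the return times. It corresponds to forgetting the last $M-m$ entries of the list. Each element of $G_{M-1}$ has $dM$ preimages in $G_M$. In $d$ of them, $M$ is a fixed point of $\rho$, with an arbitrary value of $T_M$ modulo $d$. In the other $d(M-1)$, the index $M$ is inserted into a cycle, which changes the sign of $\rho$ and preserves $\sum_iT_i$ modulo $d$.

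\section{Limit theorems}\label{sec:results}
From now on, $\sigma$ is uniformly distributed on $S_n^\Sigma$. The words are fixed, and limits refer to $n\to\infty$.

\subsection{The longest cycles}
For $g\in S_n$, let $L_1(g)\geq L_2(g)\geq\ldots$ be the cycle lengths, followed by zeros. The sequence $\Lambda(g)=(L_i(g)/n)_{i\in\N}$ belongs to
\[\Delta=\Big\{p:p_1\geq p_2\geq\ldots\geq0,\ \sum_ip_i\leq1\Big\},\]
which is compact in the product topology.

\begin{thm}\label{thm:PD}
Let $w_1,\ldots,w_s$ be admissible and let $d\in\N$. Then
\[\Big(\Lambda(w_j(\sigma)),\ \big(L_i(w_j(\sigma))\bmod d\big)_{i\in\N}\Big)_{j\leq s}\]
converges in distribution in $(\Delta\times\Z_d^\N)^s$ to $(P^j,(J^j_i)_{i\in\N})_{j\leq s}$. Here each $P^j$ has distribution $\PD$, each $J^j_i$ is uniform on $\Z_d$, and all these random variables are independent.
\end{thm}

\begin{cor}\label{cor:power}
Let $w=u^d$ with a non-power $u$. Let $P$ have distribution $\PD$, and let $J_1,J_2,\ldots$ be uniform on $[d]$, all independent. Then $\Lambda(w(\sigma))$ converges in distribution to the sequence obtained by dividing each $P_i$ into $\gcd(J_i,d)$ equal parts and ranking all parts. In particular, the limit is $\PD$ if and only if $d=1$.
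\end{cor}
\begin{proof}
A cycle of $u(\sigma)$ of length $L$ gives $\gcd(L,d)$ cycles of $w(\sigma)$ of equal length. Dividing and ranking is a continuous map on $\Delta\times\Z_d^\N$, as $p_i\leq1/i$. For $d\geq2$, the limit a.\,s.\ has equal positive entries, which is not the case under $\PD$.
\end{proof}
In the same way, Theorem~\ref{thm:PD} gives the joint limit for any finite family of nontrivial words.

\subsection{Evolving permutations}
The \emph{switching} with letter $a$ and points $x,y\in[n]$ replaces $\sigma_a$ by $(x\;y)\sigma_a$ and leaves the other generators unchanged. It does nothing if $x=y$. Let $(\sigma(i),i\in\N_0)$ be the stationary chain that starts from $\sigma$ and performs in each step a switching with independent uniform $a$, $x$ and $y$. Let $K$ be the split-merge kernel, see Section~\ref{sec:limit}.

\begin{thm}\label{thm:dyn}
Let $w$ be a cyclically reduced non-power in which $a$ and $a^{-1}$ together occur $k_a$ times. Then $(\Lambda(w(\sigma(i))),i\in\N_0)$ converges in distribution in $\Delta^{\N_0}$ to the Markov chain with initial distribution $\PD$ and transition kernel $r^{-1}\sum_{a\in\Sigma}K^{k_a}$.
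\end{thm}

\subsection{The number of cycles}
\begin{thm}\label{thm:CLT}
Let $w$ be a cyclically reduced non-power of length $\ell$. Let $C_l$ be the number of cycles of length $l$ of $w(\sigma)$, and let $N=\sum_lC_l$. We set
\[l_-=\lceil(\log n)^{3\ell+3}\rceil,\qquad l_+=\lfloor n/(\log n)^3\rfloor.\]
\begin{enumerate}
\item[(i)] The total variation distance between $(C_l)_{l_-\leq l\leq l_+}$ and a vector of independent Poisson random variables with means $1/l$ is $O(1/\log n)$.
\item[(ii)] We have $\E N=\log n+O(\log\log n)$, and $(N-\log n)/\sqrt{\log n}$ converges in distribution to a standard normal random variable.
\end{enumerate}
\end{thm}

\section{The Poisson-Dirichlet distribution and the split-merge chain}\label{sec:limit}
We represent $p\in\Delta$ by disjoint oriented circles of lengths $p_1,p_2,\ldots$ and a further set of mass $1-\sum_ip_i$, the dust. We sample $m$ independent points according to the mass. Let $\rho\in S_m$ send each sampled point to the next one on its circle and fix the points in the dust. For $\phi:S_m\to\R$, we call
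\[\Phi_\phi(p)=\E[\phi(\rho)]\]
a \emph{polynomial}. The cycles of $\rho$ form the random partition of Kingman's correspondence, and given this partition their cyclic orders are uniform. Hence polynomials are continuous on $\Delta$, see \cite[Proposition 2.9]{Ber}. They form an algebra that contains the constants and the functions $\sum_ip_i^k$ for $k\geq2$. This algebra separates points, so it is dense in $C(\Delta)$.

The distribution $\PD$ is the law of a random $p$ for which $\rho$ is uniform on $S_m$ for every $m$. It is concentrated on the sequences with sum $1$ and distinct positive entries, see \cite[Chapter 3]{Pit}.

Let $g\in S_n$, $d=1$, and let $z$ consist of $m$ independent uniform points of $[n]$. Cutting the circles of $\Lambda(g)$ into intervals of length $1/n$ couples the two ways of sampling, and we obtain
\begin{equation}\label{eq:discrete}
\big|\E[\phi(R_z(g))]-\Phi_\phi(\Lambda(g))\big|\leq m^2\max|\phi|/n.
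\end{equation}

The kernel $K$ acts on the sequences with sum $1$. One samples two points, cuts the circles there, and reconnects them crosswise. This merges two circles or splits one circle uniformly. Let $\pi\in S_{m+2k}$ transpose the last $2k$ indices in consecutive pairs. Cutting and reconnecting preserves the mass measure and acts on a sample as in \eqref{eq:mult}. Hence, on the sequences with sum $1$,
\begin{equation}\label{eq:K}
K^k\Phi_\phi=\Phi_{\phi'},\qquad\text{where }\phi'(\rho)=\phi(\pr_m(\pi\rho))\text{ for }\rho\in S_{m+2k}.
\end{equation}

\section{An example}\label{sec:ex}
Consider the proper power $w=a^2$. Its graph has two vertices, and the two edges with label $a$ exchange them. Thus there is no stacking. The points $x_v$ are $x$ and $x\sigma_a^{-1}$. If the cycle of $\sigma_a$ through $x$ has odd length, they lie at almost opposite positions on one cycle of $w(\sigma)$. If it has even length, they lie on two different cycles of equal length. In neither case do they resemble independent samples. Accordingly, the limit in Corollary~\ref{cor:power} differs from $\PD$. Proposition~\ref{prop:sample} below shows that no such dependence occurs for admissible families.

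\section{Convergence of the sampled permutations}\label{sec:conv}
In this section, we prove Theorems~\ref{thm:PD} and~\ref{thm:dyn}. The family $w_1,\ldots,w_s$ is admissible. We first describe the effect of a switching.

\begin{lem}\label{lem:switch}
Let $\sigma'$ arise from $\sigma$ by the switching with letter $a$ and points $x,y$. Let $O=o(E^j_a)$, and assume that the $2\#O$ points $x_v,y_v$, $v\in O$, are distinct. Then
\[w_j(\sigma')=\Big(\prod_{v\in O}(x_v\;y_v)\Big)w_j(\sigma).\]
Let $x'_v,y'_v$ be the corresponding points defined from $\sigma'$. For $e\in E^j_a$ and $v=o(e)$, the pair $(x'_v,y'_v)$ equals $(x_v,y_v)$ if $e$ is a forward edge, and $(y_v,x_v)$ otherwise.
\end{lem}
\begin{proof}
Let $\tau=(x\;y)$. The switching replaces $\sigma_a$ by $\tau\sigma_a$, and $\sigma_a^{-1}$ by $\sigma_a^{-1}\tau$. As $w_j$ does not end with $a^{-1}$, it inserts $\tau$ directly after the prefix $p_v$ for each $v\in O$. Since $p_v(\sigma)\tau p_v(\sigma)^{-1}=(x_v\;y_v)$, moving these factors to the left gives the first assertion. In the same way, $p_v(\sigma')$ is $p_v(\sigma)$ multiplied from the left by the transpositions that belong to the earlier vertices of $O$, and also by $(x_v\;y_v)$ if $e$ is a backward edge. These transpositions are disjoint, which gives the second assertion.
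\end{proof}

The next proposition is proved in Section~\ref{sec:color}.

\begin{prop}\label{prop:sample}
Let $b,m,d\in\N$, and let $x^1,\ldots,x^b$ be uniform points of $[n]$, independent of each other and of $\sigma$. For each $j\leq s$, fix $m$ distinct pairs $(\beta,v)\in[b]\times V_j$, and let $\zeta^j$ be the list of the corresponding points $x^\beta_v$. Let $z^1,\ldots,z^s$ be lists of $m$ uniform points each, all independent of each other and of $\sigma$.

Then, with probability tending to one, each $\zeta^j$ has distinct entries. Moreover, the total variation distance between the conditional laws, given $\sigma$, of
\[\big(R_{\zeta^j}(w_j(\sigma))\big)_{j\leq s}\quad\text{and}\quad\big(R_{z^j}(w_j(\sigma))\big)_{j\leq s}\]
converges to zero in probability.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:PD}]
Let $\nu^n_m$ be the law of $(R_{z^j}(w_j(\sigma)))_{j\leq s}$ on the finite group $G_m^s$. Every subsequence has a further subsequence along which $\nu^n_m$ converges to some $\nu_m$ for all $m$. Then $\nu_m$ is the image of $\nu_M$ under the coordinatewise projection $\pr_m$. In the first four steps, we show that $\nu_m$ is uniform. Let $M\geq\max\{5,m,2\ell_1,\ldots,2\ell_s\}$.

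\emph{Step 1: $\nu_M$ is invariant under conjugation by $G_M^s$.}
Permuting the entries of $z^j$ gives invariance under conjugation by $S_M$ in the $j$-th factor. Replacing $z^j_1$ by $z^j_1w_j(\sigma)$ also preserves the joint law of $\sigma$ and the lists. With probability $1-O(1/n)$, both the old and the new list have distinct entries. On this event, $\rho$ is unchanged. If $\rho(1)\neq1$, then $T_1$ decreases by one and $T_{\rho^{-1}(1)}$ increases by one. All other return times are unchanged. This is conjugation by a unit shift at the index $1$, and this shift together with $S_M$ generates $G_M$.

\emph{Step 2: $\nu_M$ is invariant under a multiplication.}
Fix a letter $a$. Let $\pi^j_a\in S_M$ transpose the last $2\#E^j_a$ indices in consecutive pairs, and let $\pi_a=(\pi^j_a)_{j\leq s}$. Let $x,y$ be independent uniform points, and let $\sigma'$ arise by the switching with $a$, $x$ and $y$. Let $\zeta^j$ consist of $M-2\#E^j_a$ further independent uniform points, followed by the pairs $x_v,y_v$ for $v\in o(E^j_a)$. Define $\zeta'^j$ in the same way from $\sigma'$, with the same uniform points.

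Given these uniform points, both $\sigma$ and $\sigma'$ are uniform. Hence
\[X=\big(R_{\zeta^j}(w_j(\sigma))\big)_{j\leq s}\quad\text{and}\quad X'=\big(R_{\zeta'^j}(w_j(\sigma'))\big)_{j\leq s}\]
have the same law. The further points are of the form $x^\beta_{(j,0)}$, so Proposition~\ref{prop:sample} applies. It shows that this law converges to $\nu_M$, and that each $\zeta^j$ has distinct entries with probability tending to one. On that event, Lemma~\ref{lem:switch} and \eqref{eq:mult} show that $X'$ is the conjugate of $\pi_aX$ by a deterministic element, which accounts for the exchanged pairs. By Step 1, $\nu_M$ is invariant under left multiplication by $\pi_a$.

\emph{Step 3: the invariance group.}
Let $\mathcal H$ be the group of all elements of $G_M^s$ that preserve $\nu_M$ under left multiplication. It is normal by Step 1, and it contains every $\pi_a$. Given $j$, choose $a$ with $\pi^j_a\neq1$, and an element of $S_M$ that does not commute with $\pi^j_a$. Place this element in the $j$-th factor. Its commutator with $\pi_a$ is a nontrivial even permutation in the $j$-th factor, and it is trivial in the other factors.

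As the alternating group is simple, $\mathcal H$ contains the alternating group of the $j$-th factor. The commutator of a $3$-cycle and a unit shift is a shift by $+1$ at one index and by $-1$ at another. The conjugates of this element generate all shifts with sum zero. Thus $\mathcal H$ contains, in each factor, the kernel of the homomorphism
\[G_M\to\{\pm1\}\times\Z_d,\qquad(\rho,T)\mapsto\Big(\operatorname{sgn}\rho,\sum_iT_i\Big).\]
It follows that the density of $\nu_M$ with respect to the uniform law has the form $1+\sum_{\chi\neq1}c_\chi\chi$. Here $\chi$ runs through the characters of $(\{\pm1\}\times\Z_d)^s$, and $|c_\chi|\leq1$.

\emph{Step 4: projection.}
Consider a nontrivial character $(\operatorname{sgn}\rho)^\alpha\omega^{\sum_iT_i}$ of one factor, where $\alpha\in\{0,1\}$ and $\omega^d=1$. By the description of the preimages in Section~\ref{sec:prelim}, its average over the preimages of an element of $G_{M-1}$ is the corresponding character of that element, multiplied by
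\[\frac{(-1)^\alpha(M-1)+\mathbf 1\{\omega=1\}}{M}.\]
This factor has modulus at most $(M-1)/M$. By iteration, the average of the character over a fiber of $\pr_m$ has modulus at most $m/M$. Therefore the density of $\nu_m$ differs from $1$ by at most $(2d)^sm/M$. Letting $M\to\infty$ shows that $\nu_m$ is uniform. Hence $\nu^n_m$ converges to the uniform law along the full sequence.

\emph{Step 5: the cycle lengths.}
The lists $z^j$ are independent given $\sigma$. By \eqref{eq:discrete}, we obtain
\[\E\Big[\prod_j\Phi_j(\Lambda(w_j(\sigma)))\Big]\to\prod_j\E[\Phi_j(P^j)]\]
for all polynomials $\Phi_1,\ldots,\Phi_s$. This proves the joint convergence of the sequences $\Lambda(w_j(\sigma))$.

To include the residues, fix $k\in\N$. Let $N^j_i$ be the number of entries of $z^j$ on the $i$-th longest cycle of $w_j(\sigma)$. Then
\[\E\sum_i\big(N^j_i/m-L_i(w_j(\sigma))/n\big)^2\leq1/m.\]
Moreover, $P^j_1>\ldots>P^j_{k+1}>0$ a.\,s. Let first $n$ and then $m$ tend to infinity. With probability tending to one, the $k$ longest cycles of the sampled $\rho$ then lie on the $k$ longest cycles of $w_j(\sigma)$, in the same order, and their lengths divided by $m$ approximate the numbers $L_i(w_j(\sigma))/n$. The sum of the return times along a cycle of $\rho$ is the length of the underlying cycle of $w_j(\sigma)$. Under the uniform law on $G_m^s$, the residues of these sums are independent and uniform, given the $s$ permutations $\rho$. This yields the assertion.
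\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Let $s=d=1$, and write $\Lambda_i=\Lambda(w(\sigma(i)))$. Given $\phi:S_m\to\R$, let $\phi_a$ be the function $\phi'$ in \eqref{eq:K} for $k=k_a$. Let $\sigma'$ and $\zeta$ be as in Step 2 above, with $M=m+2k_a$. By \eqref{eq:discrete}, \eqref{eq:mult}, Lemma~\ref{lem:switch} and Proposition~\ref{prop:sample},
\[\E[\Phi_\phi(\Lambda(w(\sigma')))\mid\sigma]=\E[\phi_a(R_\zeta(w(\sigma)))\mid\sigma]+o(1)=\Phi_{\phi_a}(\Lambda(w(\sigma)))+o(1),\]
where the error terms converge to zero in $L^1$. By stationarity, for each $i$,
\[\E[\Phi_\phi(\Lambda_{i+1})\mid\sigma(0),\ldots,\sigma(i)]-r^{-1}\sum_a\Phi_{\phi_a}(\Lambda_i)\to0\quad\text{in }L^1.\]
By \eqref{eq:K}, the limit chain satisfies this relation without error. Products of polynomials are polynomials. Induction on $i$, starting from Theorem~\ref{thm:PD}, therefore gives the convergence of $\E[\Phi_0(\Lambda_0)\cdots\Phi_i(\Lambda_i)]$ to the corresponding expectation for the limit chain, for all polynomials $\Phi_0,\ldots,\Phi_i$. This suffices as $\Delta$ is compact and the polynomials are dense.
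\end{proof}

\section{Almost invariant colorings}\label{sec:color}
Let $q\geq2$, and let $\theta=(\theta_e)$ assign a permutation of $[q]$ to each edge. Let $Y=(Y_v)_{v\in V}$ have law $\mu$ on $[q]^V$. For $W\subset V$, we write $Y_W=(Y_v)_{v\in W}$. We call $\mu$ \emph{consistent} with $\theta$ if, for each letter $a$, the vectors $(\theta_e(Y_{o(e)}))_{e\in E_a}$ and $(Y_{t(e)})_{e\in E_a}$ have the same law. With the Shannon entropy $H$, we define
\[\delta(\mu)=\sum_{a\in\Sigma}H(Y_{t(E_a)})-H(Y),\qquad I(\mu)=\sum_{v\in V}H(Y_v)-H(Y).\]
Thus $I(\mu)$ is the relative entropy of $\mu$ with respect to the product of its marginals.

\begin{lem}\label{lem:entropy}
Let $w_1,\ldots,w_s$ be admissible.
\begin{enumerate}
\item[(i)] If $\mu$ is consistent with $\theta$, then $\delta(\mu)\geq0$. Equality implies that the $Y_v$, $v\in V$, are independent.
\item[(ii)] Let $s=1$ and $\ell=\ell_1$. If $|H(Y_{o(A)})-H(Y_{t(A)})|\leq\kappa$ for all letters $a$ and all $A\subset E_a$, then $I(\mu)\leq\ell\,\delta(\mu)+3\ell^2\kappa$.
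\end{enumerate}
\end{lem}

A \emph{coloring} is a map $f=(f_v)_{v\in V}:[n]\to[q]^V$. Its \emph{type} $\mu_f$ is the law of $f(x)$ for a uniform point $x$. A point $x$ is a \emph{defect} for the letter $a$ if $f_{t(e)}(x\sigma_a)\neq\theta_e(f_{o(e)}(x))$ for some $e\in E_a$. We call $f$ \emph{almost invariant} for $\theta$ if there are at most $q$ defects for each letter.

\begin{lem}\label{lem:moment}
Let $2\leq q\leq n$, $Q=q^{\#V}$ and $\lambda\geq0$. For each $\theta$, the expected number of almost invariant colorings $f$ with $\delta(\mu_f)\geq\lambda$ is at most $(n+1)^{(3r+1)Q}e^{-n\lambda}$.
\end{lem}

We first deduce the proposition from these two lemmas.

\subsection{Proof of Proposition~\ref{prop:sample}}
Let $\eta\in(0,1)$, and let $n$ be large. For each $j$, we divide $[n]$ into \emph{pieces} of at most $\eta n$ points as follows. We cut each cycle of $w_j(\sigma)$ with more than $\eta n$ points into \emph{arcs} of consecutive points, with sizes between $\eta n/3$ and $\eta n$. We collect the other cycles into \emph{bundles} of at most $\eta n$ points, such that the cycles in a bundle have the same length modulo $d$. By merging bundles as long as possible, we may assume that at most $d$ of them have at most $\eta n/2$ points. Then there are at most $3/\eta+d$ pieces.

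The color $\gamma_j(z)$ of a point $z$ in a bundle is that bundle. The color of a point in an arc is the arc together with the position of the point in it modulo $d$. We number the colors by elements of $[q]$, where $q=\lceil sd(3/\eta+d)\rceil$. There is a permutation $\theta_j$ of $[q]$ with
\[\gamma_j(z\,w_j(\sigma))=\theta_j(\gamma_j(z))\]
for all $z$ except the last points of the arcs.

Set $f_v(x)=\gamma_j(x_v)$ for $v\in V_j$. Let $\theta_e=\theta_j$ for the last edge of the $j$-th circle, and let $\theta_e$ be the identity for all other edges. For an edge $e\in E_a$ that is not a last edge, we have $(x\sigma_a)_{t(e)}=x_{o(e)}$. For the last edge of the $j$-th circle, we have $(x\sigma_a)_{t(e)}=x_{o(e)}w_j(\sigma)$. Hence there are at most $3s/\eta\leq q$ defects, and $f$ is almost invariant for $\theta$. In particular, the laws in the definition of consistency differ for $\mu_f$ by at most $q/n$ in total variation.

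Let $\ep>0$. The laws on $[q]^V$ form a compact set, $\delta$ is continuous, and there are finitely many $\theta$. By Lemma~\ref{lem:entropy}(i), there is therefore $\lambda>0$ with the following property. If $\mu$ is consistent with some $\theta$ up to an error $\lambda$ in total variation and $\delta(\mu)\leq\lambda$, then $\mu$ is within $\ep$ of the product of its marginals. By Lemma~\ref{lem:moment} and a union bound over $\theta$, this applies to $\mu_f$ with probability tending to one.

Fix $\sigma$ in this event. The marginal of $\mu_f$ at $v\in V_j$ is the law of the color of a uniform point under $\gamma_j$. As $x^1,\ldots,x^b$ are independent, the joint law of the colors of the entries of $\zeta^1,\ldots,\zeta^s$ is within $b\ep$ of that for $z^1,\ldots,z^s$. With probability at least $1-sm^2\eta$, the entries of each $z^j$ lie in distinct pieces.

If the entries of a list lie in distinct pieces, then they are distinct, and their colors determine the sampled permutation. Indeed, an entry in a bundle is the only entry on its cycle, and its return time modulo $d$ is given by the bundle. For the entries in arcs, the arcs determine the cyclic order, and the positions modulo $d$ determine the return times modulo $d$.

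Thus both the total variation distance in the proposition and the conditional probability of a repeated entry are at most $b\ep+sm^2\eta$. As $\ep$ and $\eta$ are arbitrary, the proposition follows.\qed

\subsection{Proofs of Lemmas~\ref{lem:entropy} and~\ref{lem:moment}}
\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
(i) For $j\leq s$, let $U=V_1\cup\ldots\cup V_{j-1}$ and $E^U_a=E^1_a\cup\ldots\cup E^{j-1}_a$. By the chain rule, $\delta(\mu)=\sum_j\delta_j$ with
\[\delta_j=\sum_aH(Y_{t(E^j_a)}\mid Y_{t(E^U_a)})-H(Y_{V_j}\mid Y_U).\]
Fix $j$ and a stacking of $V_j$. For $v\in V_j$ and $e\in E^j_a$, we set $A_e=E^U_a\cup\{e'\in E^j_a:e'<e\}$ and
\[h(v)=H\big(Y_v\mid Y_U,(Y_u)_{u\in V_j,\,u<v}\big),\qquad\hat h(e)=H(Y_{t(e)}\mid Y_{t(A_e)}).\]
The chain rule gives $\delta_j=\sum_e\hat h(e)-\sum_vh(v)$, where the sums run over the $j$-th circle. By consistency, we also have $\hat h(e)=H(Y_{o(e)}\mid Y_{o(A_e)})$. By the stacking property, each vertex of $t(A_e)$ lies in $U$ or below $t(e)$, and each vertex of $o(A_e)$ lies in $U$ or below $o(e)$. As conditioning reduces entropy,
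\begin{equation}\label{eq:edge}
\hat h(e)\geq\max\{h(o(e)),h(t(e))\}.
\end{equation}
Each vertex is an end of an edge exactly twice, and the edges form a circle. Hence
\begin{equation}\label{eq:osc}
\delta_j\geq\tfrac12\sum_e|h(o(e))-h(t(e))|\geq\max h-\min h\geq0.
\end{equation}

Now let $\delta(\mu)=0$, so that all $\delta_j$ vanish. We argue by induction on $j$ and assume that the $Y_u$, $u\in U$, are independent. By \eqref{eq:edge} and \eqref{eq:osc}, both $h$ and $\hat h$ are constant with the value
\[h_0=H(Y_{V_j}\mid Y_U)/\ell_j.\]
The same holds for the reversed stacking, with the same $h_0$. Therefore
\[H(Y_{t(A)}\mid Y_{t(E^U_a)})=h_0\,\#A\]
for every initial segment and every final segment $A$ of $E^j_a$. We apply submodularity of the conditional entropy to the segments $\{e'\leq e\}$ and $\{e'\geq e\}$, whose union is $E^j_a$ and whose intersection is $\{e\}$. This gives the first inequality in
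\[h_0\geq H(Y_{t(e)}\mid Y_{t(E^U_a)})\geq H(Y_{t(e)}\mid Y_U)\geq h(t(e))=h_0.\]
So equality holds throughout. By consistency, the same is true with $o$ in place of $t$. Thus the conditional law of $Y_{t(e)}$ given $Y_U$ is a function of $Y_{t(E^U_a)}$, and that of $Y_{o(e)}$ is a function of $Y_{o(E^U_a)}$. Moreover, $H(Y_v\mid Y_U)=h_0$ for all $v\in V_j$.

The support of $Y_U$ is a product set by the induction hypothesis. A function on a finite product set depends on a unique smallest set of coordinates. Let $D_v\subset U$ be this set for the conditional law of $Y_v$ given $Y_U$. For $e\in E^j_a$, we have shown that $D_{o(e)}\subset o(E^U_a)$ and $D_{t(e)}\subset t(E^U_a)$. By consistency, an edge $e'\in E^U_a$ satisfies $o(e')\in D_{o(e)}$ if and only if $t(e')\in D_{t(e)}$.

Suppose that some $D_v$ is nonempty. Then all of them are nonempty, and starting from a vertex of $D_{(j,0)}$ we can follow a path in $U$ that spells arbitrarily high powers of $w_j$. This path does not backtrack, as $w_j$ is cyclically reduced. So it winds around one circle $V_i$, $i<j$, in a fixed direction. After $\ell_i\ell_j$ steps, we find that $w_j^{\ell_i}$ is conjugate to $w_i^{\pm\ell_j}$. In a free group, a nontrivial element is a positive power of exactly one non-power. Hence $w_j$ is conjugate to $w_i^{\pm1}$, which contradicts admissibility.

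Thus each $Y_v$, $v\in V_j$, is independent of $Y_U$, and $H(Y_v)=h_0$. It follows that $H(Y_{V_j}\mid Y_U)=\sum_{v\in V_j}H(Y_v)$. Therefore the $Y_v$, $v\in U\cup V_j$, are independent, which completes the induction.

(ii) Here $U$ is empty. Inequality \eqref{eq:edge} holds up to an error $2\kappa$, so $\max h-\min h\leq\delta(\mu)+2\ell\kappa$. The lowest vertex $v_0$ satisfies $h(v_0)=H(Y_{v_0})$, and $H(Y_v)\leq H(Y_{v_0})+\ell\kappa$ for all $v$. Hence
\[I(\mu)=\sum_v\big(H(Y_v)-h(v)\big)\leq\ell(\max h-\min h+\ell\kappa)\leq\ell\,\delta(\mu)+3\ell^2\kappa.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moment}]
We use the standard estimates for types \cite[Section 11.1]{CT}. There are at most $(n+1)^Q$ types, and the multinomial coefficient of a type with entropy $H$ on at most $Q$ symbols lies between $(n+1)^{-Q}e^{nH}$ and $e^{nH}$.

Fix a coloring $f$, let $Y$ have law $\mu_f$, and fix a letter $a$. For $c\in[q]^{E_a}$, let $n_c$ be the number of points $x$ with $(f_{t(e)}(x))_{e\in E_a}=c$. To specify a permutation $\sigma_a$ with at most $q$ defects, we choose $q$ points that include the defects, and we choose their images. There are at most $n^{2q}$ possibilities. Each other point must be mapped into a prescribed one of the classes of sizes $n_c$, which leaves at most $\prod_cn_c!$ possibilities. So the probability of at most $q$ defects for $a$ is bounded by
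\[n^{2q}\prod_cn_c!\Big/n!\leq(n+1)^{3Q}\exp\big(-nH(Y_{t(E_a)})\big).\]
The generators are independent. We multiply these bounds over $a$, sum over the at most $e^{nH(Y)}$ colorings of a given type, and sum over the types with $\delta(\mu)\geq\lambda$.
\end{proof}

\section{Cycles of intermediate length}\label{sec:number}
In this section, we prove Theorem~\ref{thm:CLT}. Let $s=1$ and $g=w(\sigma)$, and let $n$ be large. Constants depend only on $w$ and $r$. We need a quantitative form of the independence from Section~\ref{sec:color}.

\begin{lem}\label{lem:good}
We have $\E N=O(\log n)$. Moreover, there are a constant $c$ and an event $\G$, determined by $\sigma$, with $\P(\G^c)\leq n^{-2}$, on which $N\leq c\log n$ and the following holds. Let $2\leq q\leq n$, and let $\gamma:[n]\to[q]$ satisfy $\gamma(zg)=\gamma(z)$ for all but at most $q$ points $z$. Let $\bar\mu$ be the law of $\ell$ independent copies of the color of a uniform point, indexed by $V$. Then, for all $B\subset[q]^V$,
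\begin{equation}\label{eq:good}
\#\{x:(\gamma(x_v))_{v\in V}\in B\}\leq2n\bar\mu(B)+cq^\ell\log n.
\end{equation}
\end{lem}
\begin{proof}
Let all $\theta_e$ be the identity. As in Section~\ref{sec:color}, $f_v(x)=\gamma(x_v)$ defines an almost invariant coloring. For $q=2$, there are $2^N$ maps $\gamma$ that are constant on the cycles of $g$. They give distinct colorings with consistent types. Lemmas~\ref{lem:entropy}(i) and~\ref{lem:moment} yield $\E[2^N]\leq n^{O(1)}$. The assertions on $N$ follow from the inequalities of Jensen and Markov.

By Lemma~\ref{lem:moment} and a union bound over $q$, with probability at least $1-n^{-3}$, all almost invariant colorings satisfy $n\delta(\mu_f)=O(q^\ell\log n)$. Changing one of $n$ values changes the entropy of their empirical law by at most $\log(en)/n$. Hence Lemma~\ref{lem:entropy}(ii) applies with $\kappa=q\log(en)/n$, and it gives $nI(\mu_f)=O(q^\ell\log n)$. Finally, the variational formula for the relative entropy yields
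\[\mu_f(B)\leq I(\mu_f)+\log\int e^{\mathbf 1_B}\,d\bar\mu\leq I(\mu_f)+2\bar\mu(B).\qedhere\]
\end{proof}

Let $a$ be the last letter of $w$, let $O=o(E_a)$ and $k=\#O$, and let $u\in O$ be the origin of the last edge. This is a forward edge. We call a list of points \emph{sparse} if its entries are distinct and all its return times under $g$ exceed $3l_+$. We call $x$ \emph{regular} if $(x_v)_{v\in O}$ is sparse. We call $(x,y)$ \emph{regular} if the list of the points $x_v$, $v\in O$, and $y_v$, $v\in O\setminus\{u\}$, is sparse.

\begin{lem}\label{lem:regular}
There is a deterministic $\ep=O((\log n)^{-2})$ such that the following holds on $\G$. At most $\ep n$ points $x$ are not regular. If $x$ is regular and $Z$ is a set of at least $l_-$ consecutive points of a cycle of $g$, possibly the whole cycle, then there are at most $\ep\,\#Z$ points $y$ for which $y_u\in Z$ and $(x,y)$ is not regular.
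\end{lem}
\begin{proof}
We cut each cycle with more than $3l_+$ points into arcs with between $3l_+$ and $6l_+$ points, and we give each arc its own color. The other cycles receive the color $0$. They contain at most $3cl_+\log n$ points. For the second assertion, we refine these colors by recording membership in $Z$. Then \eqref{eq:good} applies with $q=O((\log n)^3)$, and its last term is $O((\log n)^{3\ell+1})$.

If $x$ is not regular, then some $x_v$ has the color $0$, or two of the $x_v$ lie in equal or neighboring arcs. Under $\bar\mu$, this has probability $O(l_+\log n/n)=O((\log n)^{-2})$, which gives the first assertion.

Let $x$ be regular and $(x,y)$ not regular. Then some $y_v$ with $v\in O\setminus\{u\}$ has the color $0$, or it lies in the same arc as another entry of the list or in a neighboring one. For fixed $x$, this event has probability $O((\log n)^{-2})$ under $\bar\mu$. It does not involve the coordinate $u$, so under $\bar\mu$ it is independent of the event $y_u\in Z$. The second assertion follows from \eqref{eq:good} and $\#Z\geq(\log n)^{3\ell+3}$.
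\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CLT} (beginning)]
Let $C=(C_l)_{l_-\leq l\leq l_+}$, and let $\mathbf e_l$ denote the unit vectors. Let $x,y$ be independent uniform points. For $l_-\leq l\leq l_+$, we define two events in terms of the list of the $2k$ points $x_v,y_v$, $v\in O$. In both events, these points are distinct.

In the event $A_l$, the point $x_u$ returns to the list at $y_u$ after $l$ steps, and the other $2k-1$ return times exceed $l_+$. In the event $B_l$, the point $y_u$ returns to the list at itself after $l$ steps, and the other return times exceed $l_+$.

The switching with $a$, $x$ and $y$ is a measure-preserving involution of the triples $(\sigma,x,y)$. By Lemma~\ref{lem:switch}, it exchanges $A_l$ and $B_l$. It does not change the cycles that avoid the list. On $A_l$, all cycles that meet the list are longer than $l_+$, and after the switching this is true except for one cycle of length $l$. So on $A_l$, the switching changes $C$ into $C+\mathbf e_l$. For every function $\psi$ with $|\psi|\leq1$, we obtain
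\begin{equation}\label{eq:balance}
\E[\psi(C+\mathbf e_l);A_l]=\E[\psi(C);B_l].
\end{equation}

The event $A_l$ is contained in $\{y_u=x_ug^l\}$, which has conditional probability $1/n$ given $\sigma$. The event $B_l$ is contained in the event that $y_u$ lies on a cycle of length $l$, which has conditional probability $lC_l/n$. In both cases, the two events agree when $(x,y)$ is regular. Multiplying \eqref{eq:balance} by $n$, we get
\begin{equation}\label{eq:palm}
\big|\E[\psi(C+\mathbf e_l)]-\E[lC_l\psi(C)]\big|\leq\alpha_l+\beta_l,
\end{equation}
where
\begin{align*}
\alpha_l&=n\,\P(y_u=x_ug^l,\ (x,y)\text{ is not regular}),\\
\beta_l&=n\,\P(y_u\text{ lies on a cycle of length }l,\ (x,y)\text{ is not regular}).
\end{align*}

Lemma~\ref{lem:regular}, applied to the cycles of length $l$, gives $\beta_l\leq2\ep\E[lC_l]+1/n$. For $l_-\leq R\leq l_+$ and regular $x$, the points $x_ug^l$ with $R\leq l<2R$ are distinct and consecutive. Applying the lemma to this set gives $\sum_{R\leq l<2R}\alpha_l\leq(2\ep+n^{-2})R$. We sum over $O(\log n)$ dyadic blocks and use $\E N=O(\log n)$ to obtain
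\begin{equation}\label{eq:sum}
\sum_{l=l_-}^{l_+}\frac{\alpha_l+\beta_l}{l}=O(1/\log n).
\end{equation}

We now use Stein's method in the form of Barbour \cite{Bar}. Let $\Pi$ be the product Poisson law in (i), and let $S$ be a set of vectors. There is a function $F$ with
\[\sum_{l=l_-}^{l_+}\Big(\tfrac1l\big(F(\xi+\mathbf e_l)-F(\xi)\big)-\xi_l\big(F(\xi)-F(\xi-\mathbf e_l)\big)\Big)=\mathbf 1_S(\xi)-\Pi(S)\]
and $|F(\xi+\mathbf e_l)-F(\xi)|\leq1$ for all $\xi$ and $l$. Indeed, the left-hand side is the generator of an immigration-death process with stationary law $\Pi$, and the bound holds as an additional particle dies at rate $1$. We set $\xi=C$, take expectations, and apply \eqref{eq:palm} to $\psi(\xi)=(F(\xi)-F(\xi-\mathbf e_l))\mathbf 1\{\xi_l\geq1\}$. This bounds $|\P(C\in S)-\Pi(S)|$ by the sum in \eqref{eq:sum}, which proves (i).
\end{proof}

For (ii), it remains to bound the number of cycles outside this range.

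\begin{lem}\label{lem:rest}
The expected number of cycles of $g$ with length below $l_-$ or above $l_+$ is $O(\log\log n)$.
\end{lem}
\begin{proof}
For $l<l_-$, we use the exposure argument of \cite{BrS}. We follow the point $1$ through the $l\ell$ letters of $w^l$ and reveal values of the generators when they are needed. A newly revealed value that is an already visited point is called a coincidence. The probability of two or more coincidences is $O(l^4/n^2)$.

Suppose that $1$ lies on a cycle of length $l$ and that there is at most one coincidence. The traversed graph is connected, and its number of edges minus its number of vertices is the number of coincidences minus one. All its degrees are at least two, as $w$ is cyclically reduced. So the graph is a circle. The word read along this circle is a root of $w^l$, hence a power of $w$. It equals $w^l$, as the cycle of $1$ has length $l$. Thus the last step reveals a new value, and this value is $1$. This has probability at most $1/(n-l\ell)$. It follows that $\E[lC_l]\leq1+o(1)$ uniformly in $l<l_-$.

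Now let $l_+<l\leq n/(12k)$. Let $B'_l$ be the event that the $2k$ points $x_v,y_v$, $v\in O$, are distinct and that $y_u$ lies on a cycle of length $l$ which contains no other of these points. By Lemma~\ref{lem:switch}, the switching maps $B'_l$ into $\{y_u=x_ug^l\}$. Hence $\P(B'_l)\leq1/n$.

On $\G$, let $Z$ be a cycle of length $l$, and consider the $nl$ pairs $(x,y)$ with $y_u\in Z$. The fraction of these pairs that are not regular is at most $2\ep$. The fraction with some $x_v\in Z$, $v\in O$, is at most $kl/n$. The fraction with some $y_v\in Z$, $v\in O\setminus\{u\}$, is at most $2kl/n+o(1)$, by \eqref{eq:good} for the two colors $Z$ and $[n]\setminus Z$. These fractions add up to at most $1/2$, and the remaining pairs belong to $B'_l$. Therefore $\E[lC_l;\G]/(2n)\leq\P(B'_l)$, that is, $\E[C_l;\G]\leq2/l$.

Finally, there are at most $12k$ cycles longer than $n/(12k)$, and $\G^c$ contributes at most $1/n$ to the expectation. The lemma follows by summation over $l$.
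\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CLT} (end)]
Let $N'=\sum_{l=l_-}^{l_+}C_l$ and $\lambda_n=\sum_{l=l_-}^{l_+}1/l=\log n+O(\log\log n)$. By \eqref{eq:palm} with $\psi=1$ and by \eqref{eq:sum}, we have $\E N'=\lambda_n+o(1)$. By (i), the law of $N'$ is within $o(1)$ in total variation of the Poisson law with mean $\lambda_n$. Lemma~\ref{lem:rest} gives $\E[N-N']=O(\log\log n)$. Both assertions in (ii) follow.
\end{proof}

\section*{List of notation}
{\small\noindent
\textbf{Words and graphs} (Section~\ref{sec:words})\\
$\Sigma$, $r$: alphabet and its size; $\sigma$: uniform generators; $\ell_j$: length of $w_j$\\
$V_j$, $E^j_a$: vertices and edges with label $a$ of the $j$-th circle; $o(e)$, $t(e)$: origin and terminus\\
$p_v$: prefix that ends at $v$; $x_v=x\,p_v(\sigma)^{-1}$

\smallskip\noindent
\textbf{Cycles and samples} (Sections~\ref{sec:prelim} to~\ref{sec:limit})\\
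$L_i$, $\Lambda$: ranked and normalized cycle lengths; $C_l$, $N$: numbers of cycles\\
$T_i$: return times; $R_z(g)\in G_m$: sampled permutation; $\pr_m$: projection\\
$\Phi_\phi$: polynomial on $\Delta$; $K$: split-merge kernel

\smallskip\noindent
\textbf{Colorings} (Section~\ref{sec:color})\\
$\mu_f$: type of the coloring $f$; $\delta(\mu)$, $I(\mu)$: entropy functionals\par}

\end{document}
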